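\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{\bf Rational Hypergeometric Functions:\\
The Exact Range of the Resultant Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\operatorname{Gr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Cattani, Dickenstein and Sturmfels conjectured that a toric discriminant
divides the denominator of a rational hypergeometric function only if it
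is a resultant. They proved this for toric varieties of dimension at most
three. We determine the dimensions in which the conjecture holds: it is
true up to dimension five and in all odd dimensions, and false in every
even dimension from six on. In codimension three we find all
counterexamples. They come from a single configuration of ten points.
In arbitrary dimension we prove the conjecture for smooth toric varieties,
and we show that every counterexample has lattice width one.
\end{abstract}

\section{Introduction}

For which toric varieties must the denominator of a rational hypergeometric
function be built from resultants? We study this question for the functions
of Gel'fand, Kapranov and Zelevinsky \cite{gkz89}.

Let $A$ be an integer $d\times s$-matrix of rank $d\geq2$, with distinct
columns $a_1,\dots,a_s$ and with $(1,\dots,1)$ in its row span. The toric
variety $X_A\subset\CP^{s-1}$ has dimension $n=d-1$ and codimension
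$m=s-d$. We call these the {\it dimension} and {\it codimension} of $A$.
The discriminant $D_A$ is the irreducible equation of the dual variety of
$X_A$ if that variety is a hypersurface, and is $1$ otherwise.

\begin{definition}
A function $f(x_1,\dots,x_s)$ is {\it $A$-hypergeometric of degree}
$\beta\in\C^d$ if $\sum_j a_jx_j\partial_jf=\beta f$ and $f$ is killed by
the toric operators $\partial^u-\partial^v$, where $u,v\in\N^s$ and $Au=Av$.
The configuration $A$ is {\it gkz-rational} if $D_A$ is not a monomial and
some rational $A$-hypergeometric function has a pole along $D_A=0$.
\end{definition}

An {\it essential Cayley configuration} is one that is affinely isomorphic to
$$\bigcup_{i=0}^r\ \{e_i\}\times A_i\ \subset\ \Z^{r+1}\times\Z^r,$$
where $\dim\sum_{i\in I}A_i\geq|I|$ for all proper subsets $I$ of
$\{0,\dots,r\}$. It has dimension $2r$, and its discriminant is the sparse
resultant of $A_0,\dots,A_r$.

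\begin{conjecture}[{Cattani, Dickenstein, Sturmfels
\cite[Conjecture 1.3]{cds}}]\label{conj}
The gkz-rational configurations are exactly the essential Cayley
configurations.
\end{conjecture}

Theorem 1.5 of \cite{cds} states that essential Cayley configurations are
gkz-rational, and that the converse holds for $n\leq3$. The same paper
treats $m=1$. Cattani and Dickenstein \cite{cd} settled the case
$(n,m)=(4,2)$, and Cattani, Dickenstein and Rodriguez Villegas \cite{cdrv}
settled $m=2$. Our first result replaces the hypothesis $n\leq3$ by the
optimal one.

\begin{theorem}\label{thm:dim}
Conjecture \ref{conj} holds for all configurations of dimension $n$ if and
only if $n\leq4$ or $n$ is odd.
\end{theorem}

The main positive case is that of toric fourfolds of arbitrary codimension.
To see what goes wrong in dimension six, let $A_{10}$ be the support of
\begin{equation}\label{ten}
x_0+\sum_{i=1}^3x_it_i+\sum_{i=1}^3(y_iu_i+z_iu_i^2)\,\frac{t_1t_2t_3}{t_i},
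\end{equation}
a polynomial in the variables $t_i,u_i$. The {\it Gale dual} of $A$ is the
list of the $s$ coordinate functions on $\ker A$. For $A_{10}$ it is
\begin{equation}\label{galeten}
2a,\ -a,\ 2b,\ -b,\ 2c,\ -c,\ -a-b,\ -a-c,\ -b-c,\ a+b+c
\end{equation}
in a suitable basis $a,b,c$. By a {\it pair} we shall always mean two
opposite non-zero vectors. Our second result says that, up to pairs, there
is no other exception in codimension three.

\begin{theorem}\label{thm:codim}
A configuration of codimension $m\leq3$ is gkz-rational if and only if
either it is an essential Cayley configuration, or $m=3$ and its Gale dual
consists of the vectors \eqref{galeten} and any number of pairs. These two
cases exclude each other.
\end{theorem}

The third result has no restriction on dimension or codimension.

\begin{theorem}\label{thm:general}
Let $A$ be gkz-rational.
\begin{enumerate}
\item[(a)] Some affine function maps $A$ onto $\{0,1\}$.
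\item[(b)] If $X_A$ is smooth, then $A$ is an essential Cayley configuration.
\end{enumerate}
\end{theorem}

In Section 2 we translate gkz-rationality into a condition on a Hessian and
a condition on lattice points. Section 3 shows that these conditions pass to
subsets and to projections along circuits. Theorem \ref{thm:general} is
proved in Section 4. The classifications in codimension three and in
dimension four occupy Sections 5 and 6. Section 7 treats the
counterexamples and completes the proofs.

As an illustration, which the proofs do not use, a rational
$A_{10}$-hypergeometric function is
$$\frac{y_1y_2y_3}{x_0\,y_1^2y_2^2y_3^2-z_1z_2z_3\,
(p_1^2+p_2^2+p_3^2-2p_1p_2-2p_1p_3-2p_2p_3)},
\qquad p_i=\frac{x_iy_i^2}{z_i}.$$
The quadratic form in the $p_i$ is the exceptional case in the
classification of toric polar Cremona transformations by Graf von Bothmer,
Ranestad and Sottile \cite{brs}.

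\section{The Hessian}

From now on we allow repeated points, except when speaking of
gkz-rationality. Choose coordinates such that $\Z A=\Z^d$,
$a_j=(1,\bar a_j)$ and $\bar a_1=0$. The first coordinate of a vector in
$\Z^d$ is its {\it height}. Let $P\subset\R^n$ be the convex hull of the
$\bar a_j$.

Let $V=V(A)\subset\C^s$ be the kernel of $A$, and let $B=(b_1,\dots,b_s)$ be
the Gale dual. Every spanning list of rational linear forms with sum zero is
the Gale dual of a configuration, which is unique up to affine isomorphism.
The row space $R=V^\perp$ is the space of affine functions on $A$.
We multiply vectors in $\C^s$ coordinatewise.

Put $F_x(z)=\sum_jx_je^{\bar a_j\cdot z}$. For $\ell\in V$ the hypersurface
$F_\ell=0$ is singular at $z=0$. The Hessian there is the form
$$Q_\ell(w,w')=\sum_j\ell_jw_jw'_j\qquad\text{on }R/\C\one,$$
with matrix $\sum_j\ell_j\bar a_j\bar a_j^T$. Note that
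\begin{equation}\label{kernel}
w\in\ker Q_\ell\quad\Longleftrightarrow\quad w\ell\in V.
\end{equation}
We write $H(\ell)=H_A(\ell)=\det Q_\ell$. This is a form of degree $n$ on
$V$, which we consider up to a non-zero constant.

A {\it Cayley decomposition of length $k$} is a partition of $A$ into $k$
non-empty blocks $A_i$ whose indicator functions $w_i$ lie in $R$.
Equivalently, the Gale vectors of each block have sum zero. Let
$E_i\subset\C^n$ be the span of the differences of points of $A_i$. Then
\begin{equation}\label{mu}
Q_\ell(w_i,y)=\langle y,\mu_i(\ell)\rangle,\qquad\text{where }
\mu_i(\ell)=\sum_{j\in A_i}\ell_j\bar a_j .
\end{equation}
The map $\ell\mapsto(\mu_i(\ell))_i$ sends $V$ onto the space of tuples in
$\bigoplus E_i$ with sum zero.

We collect some facts from the theory of dual defective toric varieties;
compare \cite{cc,fi,gkzbook}.

\begin{lemma}\label{basic}
\begin{enumerate}
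\item[(a)] Let $m\geq1$. The dual of $X_A$ is a hypersurface if and only if
$H\neq0$. In that case no $b_j$ is zero.
\item[(b)] If $H=0$ and $\ell\in V$ is generic, then $\ker Q_\ell$ contains a
non-constant function whose level sets form a Cayley decomposition.
\item[(c)] If $H\neq0$, $n=2r$, and $A$ has a Cayley decomposition of length
$r+1$, then $A$ is an essential Cayley configuration.
\item[(d)] If no coordinate of $\ell\in V$ is zero, then the quadratic form
$G_\ell=\sum_jb_j^2/\ell_j$ on $V$ has corank
$1+\operatorname{corank}Q_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone over the dual variety is the closure of the image of the map
$V\times R\to\C^s$, $(\ell,w)\mapsto\ell e^w$. The differential at $(\ell,0)$
has image $V+\ell R$, whose annihilator is $\{w\in R:w\ell\in V\}$. If
$b_j=0$, then the indicator function of $a_j$ lies in every $\ker Q_\ell$.
This proves (a). Multiplication by $\ell$ maps the same annihilator onto
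$\ker G_\ell$, which proves (d).

Part (b) is trivial if $V=0$. Otherwise, by biduality
\cite[Chapter 1]{gkzbook}, the hyperplane $\ell$ is tangent to $X_A$ along a
line $\one+\tau w$. Then $w\ell\in V$, and $\log(\one+\tau w)\in R$ for small
$\tau$. Hence all powers of $w$ lie in $R$, and so do the indicator
functions of its level sets.

In (c), suppose that $\dim\sum_{i\in I}E_i<|I|$ for a proper subset $I$.
Then the $\mu_i(\ell)$, $i\in I$, are always linearly dependent, and
\eqref{mu} gives $H=0$.
\end{proof}

\begin{definition}
A configuration with $m\geq1$, or its Gale dual, is {\it admissible} if $H$
is the square of a non-zero complex polynomial, so that $n=2r$ is even, and
every interior lattice point of the cone $\R_{\geq0}A$ has height greater
than $r$.
\end{definition}

\begin{lemma}\label{hodge}
Let $A$ be admissible with $n\geq2$. For generic $x$, the hypersurface
$Y_x=\{t\in(\C^*)^n:\sum_jx_jt^{\bar a_j}=0\}$ satisfies
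$\Gr^W_{n-1}H^{n-1}(Y_x)=0$.
\end{lemma}

\begin{proof}
By Danilov and Khovanskii \cite[\S\S3--4]{dk}, for $p\geq1$ the dimension of
$\Gr_F^pH_c^{n-1}(Y_x)$ is the coefficient of $T^{n-p}$ in
$$(1-T)^{n+1}\sum_{k\geq1}\#\bigl(\operatorname{int}(kP)\cap\Z^n\bigr)\,T^k .$$
It therefore vanishes for $p\geq r$. A non-zero pure Hodge structure of
weight $2r-1$ has $\Gr_F^p\neq0$ for some $p\geq r$. Hence
$\Gr^W_{n-1}H^{n-1}_c(Y_x)=0$, and Poincar\'e duality gives the claim.
\end{proof}

\begin{prop}\label{criterion}
A configuration of distinct points with $n\geq1$ is gkz-rational if and only
if it is admissible.
\end{prop}

\begin{proof}
Both conditions imply $H\neq0$. We work near a generic point of $V$. Up to
the torus action, this is a generic point of $\{D_A=0\}$. There $F_x$ has a
non-degenerate critical point $z(x)$ near $0$, with Hessian matrix $Q(x)$.
Both depend only on $x'=(x_2,\dots,x_s)$. The critical value
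$\phi(x)=x_1-\rho(x')$ is a local equation of $\{D_A=0\}$. With
$\xi_j=e^{\bar a_j\cdot z(x)}$ we have
$$\partial_j\phi=\xi_j,\qquad
\partial_i\partial_j\phi=-\xi_i\xi_j\,\bar a_i^TQ(x)^{-1}\bar a_j .$$
At a point $\ell\in V$ we have $\xi=\one$ and $Q(\ell)=Q_\ell$.

\smallskip
{\it Step 1: gkz-rationality implies that $H$ is a square.}
Let $f$ be a rational $A$-hypergeometric function with a pole of order
$k\geq1$ along $D_A=0$. Its degree is $-u$ for some $u\in\Z^d$. Let $h$ be
the height of $u$. Write $f=g(x')\phi^{-k}+O(\phi^{1-k})$. The restriction of
$g$ to $V$ is a non-zero rational function of degree $k-h$.

Let $v=v^+-v^-\in V\cap\Z^s$ be non-zero, and put
$\Theta(\xi)=\xi^{v^+}-\xi^{v^-}$. Since $\Theta(\nabla\phi)=0$
identically, the leading polar term of $\Theta(\partial)f=0$ is the
transport equation
$$\sum_j\Theta_j(\xi)\,\partial_jg+
\frac g2\sum_{i,j}\Theta_{ij}(\xi)\,\partial_i\partial_j\phi=0,$$
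where subscripts on $\Theta$ denote derivatives. At $\xi=\one$ we have
$\Theta_j=v_j$ and $\Theta_{ij}=v_i^+v_j^+-v_i^-v_j^--\delta_{ij}v_j$.
Because $Av^+=Av^-$, the second sum at $\ell\in V$ equals
$$\sum_jv_j\,\bar a_j^TQ_\ell^{-1}\bar a_j
=\operatorname{tr}(Q_\ell^{-1}Q_v)=\partial_v\log H .$$
Thus $g^2H$ is a non-zero constant on $V$. It follows that $H$ is a square.
Writing $n=2r$ and comparing degrees, we also get
\begin{equation}\label{order}
h=r+k>r .
\end{equation}

{\it Step 2: gkz-rationality implies the height condition.}
Let $\nu$ run over the primitive facet functionals of $\R_{\geq0}A$. For
positive integers $c_\nu$ put
$S_c=\{u\in\Z^d:\nu(u)\geq c_\nu\text{ for all }\nu\}$. As in \cite{bh}, we
consider families $(f_u)_{u\in S_c}$ of rational functions such that
$$\partial_jf_u=f_{u+a_j},\qquad \sum_ja_jx_jf_{u+a_j}=-uf_u .$$
The semigroup $\N A$ contains a translate of $\R_{\geq0}A\cap\Z^d$. So the
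derivatives of $f$ give such a family when all $c_\nu$ are large.

If $c_\nu\geq2$, we can lower it by one. For a new index $u$ define
$$f_u=-\frac1{\nu(u)}\sum_{j:\,\nu(a_j)>0}\nu(a_j)\,x_jf_{u+a_j}.$$
The right side involves only old indices, and it is homogeneous of degree
$-u$. The formula also holds for the old $u$. Differentiating it gives
$$-\nu(u)\,\partial_if_u=\nu(a_i)f_{u+a_i}-\nu(u+a_i)f_{u+a_i},$$
so $\partial_if_u=f_{u+a_i}$, as required.

In the end we have a rational $A$-hypergeometric function $f_u$ for every
interior lattice point $u$. Some derivative of $f_u$ is a derivative of $f$.
All derivatives of $f$ have a pole along $D_A=0$, because $\xi_j\neq0$.
Hence so does $f_u$, and \eqref{order} applies to $u$.

\smallskip
{\it Step 3: the converse.}
Let $A$ be admissible, and let $u=(h,\bar u)$ be an interior lattice point
of the cone. Up to a constant, the saddle point expansion of
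$\int e^{\tau F_x(z)+\bar u\cdot z}dz$ at $z(x)$ is
$$I=e^{\tau\phi}\sum_{i\geq0}g_i(x')\,\tau^{-r-i},\qquad
g_0=e^{\bar u\cdot z(x)}\det Q(x)^{-1/2}.$$
Each $g_i/g_0$ is a rational function of degree $-i$ in the $x_j\xi_j$. The
expansion commutes with differentiation in $x$, so the toric operators kill
$I$. On $\{D_A=0\}$ we have $\xi_j=\partial_jD_A/\partial_1D_A$, $x\xi\in V$
and $\det Q(x)=H(x\xi)$. Since $H$ is a square, all $g_i$ lie in the function
field $\C(x')(\rho)$ of that hypersurface.

The period of $e^{\bar u\cdot z}dz/dF_x$ over the vanishing cycle in $Y_x$
is $\sum_i\gamma_ig_i\phi^{r-1+i}$, with non-zero constants $\gamma_i$
\cite[Chapter 11]{agv}. Its $(h-1)$-st derivative in $x_1$ is a multiple of
the period of the residue of
$$t^{\bar u}\Bigl(\sum_jx_jt^{\bar a_j}\Bigr)^{-h}\,
\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n}.$$
Take a smooth projective toric compactification whose fan refines the
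normal fan of $P$. For generic $x$ the closure $\overline Y_x$ is smooth.
Since $\bar u$ is interior to $hP$, the form has no poles on the toric
boundary. Its residue therefore comes from $H^{n-1}(\overline Y_x)$, and it
vanishes in $H^{n-1}(Y_x)$ by Lemma \ref{hodge}. So $g_i=0$ for $i\geq h-r$.

The substitution $g(x')\tau^ke^{\tau\phi}\mapsto g(x')\partial_1^k\log\phi$,
for $k\geq1$, commutes with all $\partial_j$. It turns $\tau^hI$ into
$$\sum_{i<h-r}g_i\,\partial_1^{\,h-r-i}\log(x_1-\rho),$$
which is thus $A$-hypergeometric of degree $-u$. Summing over the conjugates
of $\rho$ over $\C(x')$ gives a rational $A$-hypergeometric function. It has
a pole along $D_A=0$ because $g_0\neq0$. Finally, $D_A$ is not a monomial,
since it vanishes on $V$ and no $b_j$ is zero.
\end{proof}

The next lemma is our source of Cayley decompositions for fourfolds.

\begin{lemma}\label{line}
Let $A$ be admissible, and suppose that $\ker Q_\ell$ is one-dimensional,
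spanned by $w$. Then the level sets of $w$ form a Cayley decomposition.
\end{lemma}

\begin{proof}
In suitable local coordinates, $F_\ell=\chi(z_1)+z_2^2+\dots+z_n^2$ with
$\chi=O(z_1^3)$. Suppose that $\chi\neq0$. Then the singularity has type
$A_k$ with $k\geq2$, and its Milnor fiber contains two cycles with
intersection number $\pm1$ \cite[Chapter 2]{agv}. The Milnor fiber embeds in
$Y_x$ for a suitable generic $x$ near $\ell$. So the map
$H^{n-1}_c(Y_x)\to H^{n-1}(Y_x)$ is non-zero. Its image is pure of weight
$n-1$, contrary to Lemma \ref{hodge}.

Hence $F_\ell=0$ is singular along a smooth curve $z(\tau)$ with $z(0)=0$.
Put $\gamma(\tau)=(e^{\bar a_j\cdot z(\tau)})_j$ and
$y=\dot\gamma/\gamma\in R$. Then $\ell\gamma$, $\ell\dot\gamma$ and
$\ell\ddot\gamma$ lie in $V$. By \eqref{kernel}, $y$ spans
$\ker Q_{\ell\gamma}$ for small $\tau$.

The differential of $H$ at $\ell\gamma$ is a non-zero multiple of
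$\ell'\mapsto Q_{\ell'}(y,y)$. It vanishes because $H$ is a square. Thus
$y^2\in R$, and so $\ddot\gamma/\gamma=\dot y+y^2\in R$. By \eqref{kernel}
again, $\ddot\gamma/\gamma$ lies in the span of $\one$ and $y$. That is,
$\ddot\gamma$ lies in the span of $\gamma$ and $\dot\gamma$. Therefore
$\gamma$ traces out the line $\one+\tau w$ in $X_A$, and we finish as in
Lemma \ref{basic}(b).
\end{proof}

\section{Circuits and projections}

Let $\psi(x)=x-\lfloor x\rfloor-\frac12$. For a list $S$ of non-zero Gale
vectors put
$$\sigma(S)=\sum_{b\in S}b,\qquad L_S=\sum_{b\in S}\psi(b).$$
We regard $L_S$ as a function on the torus $(V\cap\R^s)/(V\cap\Z^s)$, and we
ignore sets of measure zero. The {\it Landau function} $L=L_B$ takes its
values in $\frac s2+\Z$. Its relation to interior lattice points is known;
see for instance \cite[Theorem 3.6]{hk}.

\begin{lemma}\label{landau}
Let $m\geq1$ and let $H$ be a non-zero square. Then $A$ is admissible if and
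only if $|L|\leq(m-1)/2$.
\end{lemma}

\begin{proof}
For generic $\lambda\in V\cap\R^s$, the vector
$\sum_j(\lambda_j-\lfloor\lambda_j\rfloor)a_j$ is an interior lattice point
of height $L(\lambda)+s/2$. Conversely, an interior lattice point can be
written as $Ak$ with $k\in\Z^s$, and as $Ac$ with $c$ positive and generic.
Its height is at least $L(c-k)+s/2$. It remains to note that $s=2r+1+m$ and
that $L$ is odd.
\end{proof}

Suppose that $A=A_0\cup A_1$ is a Cayley decomposition and that
$K=E_0\cap E_1$ is a line. Let $\bar A_i$ be the image of $A_i$ modulo $K$.
Then $\mu_i$ is a non-zero linear form on $V(\bar A_i)$, and
\begin{equation}\label{split}
V=\{\mu_0+\mu_1=0\}\subset V(\bar A_0)\oplus V(\bar A_1),\qquad
H_A=\mu_0^2\,H_{\bar A_0}H_{\bar A_1}.
\end{equation}
Indeed, by \eqref{mu}, the indicator $w_0$ is orthogonal to all functions
that are constant along $K$. Modulo $\one$ and $w_0$, these functions are
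spanned by those vanishing on $A_1$ and those vanishing on $A_0$, and these
two spaces are orthogonal.

A {\it circuit} $Z\subseteq A$ is the support of a non-zero $v\in V$ of
minimal support. Let $A/Z$ be the projection of $A$ along the affine span of
$Z$, in which the image of $Z$ is counted once. Its Gale dual lives on
$V/\C v$. It consists of the $b_j$ with $j\notin Z$ and of minus their sum.

\begin{lemma}\label{minors}
\begin{enumerate}
\item[(a)] A full-dimensional subconfiguration $A'$ of an admissible
configuration is admissible if $H_{A'}\neq0$.
\item[(b)] Adding a pair $\pm e$ to $B$ multiplies $H$ by $e^2$ and does not
change $L$. Adding a pair preserves admissibility, and so does removing one
if $m\geq2$.
\item[(c)] If $A$ is admissible, $m\geq2$, and $Z$ is a circuit with
$H_{A/Z}\neq0$, then $A/Z$ is admissible.
\end{enumerate}
\end{lemma}

The operation in (b) is the Lawrence twist of Kurylenko and Nill \cite{kn}.
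Averaging over circles, which we use for (c), is also used by Hofscheier
and Kurylenko \cite{hk}.

\begin{proof}
In (a), $H_{A'}$ is a restriction of $H_A$, while the cone and the lattice
can only shrink.

In (b), take the two points of the pair as the block $A_0$. If the other
Gale vectors span, then these points are distinct, $K=E_0$, and
\eqref{split} applies. If they do not span and $m\geq2$, then the two points
coincide and $H=0$ by \eqref{mu}. The rest follows from Lemma \ref{landau}.

In (c), the kernel of $Q_v$ consists of the functions constant on $Z$, by
\eqref{kernel}. So $Q_v$ has rank $k=\dim Z$, and
$$H_A(v+\epsilon\ell)=\epsilon^{n-k}H_{A/Z}(\ell)+O(\epsilon^{n-k+1}).$$
Hence $H_{A/Z}$ is a square and $n-k$ is even. The average of $L$ over the
circles parallel to $v$ is $\sum_{j\notin Z}\psi(b_j)$, so this sum is at
most $(m-1)/2$ in absolute value. The Landau function $L'$ of $A/Z$ has one
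more term, whence $|L'|<m/2$. As $A/Z$ has $m+n-k$ points, $L'$ takes values
in $\frac m2+\Z$. Therefore $|L'|\leq(m-2)/2$.
\end{proof}

Suppose that no $b_j$ is zero. A {\it class} is a maximal sublist $\delta$
of parallel vectors of $B$. It is {\it neutral} if $\sigma(\delta)=0$. The
form $G_\ell$ is the sum of $\sigma(\delta)^2/\sigma(\delta)(\ell)$ over the
non-neutral classes. Lemma \ref{basic}(d) therefore gives two facts. If
$m\geq2$ and $H\neq0$, then the vectors $\sigma(\delta)$ span $V^*$. If
$m=2$ and some class is not neutral, then $H\neq0$.

We shall count classes with the $L^2$-norm, following the method of Bell and
Bober \cite{bb} and of Soundararajan \cite{sound} for factorial ratios. The
functions $L_\delta$ have mean zero. They are pairwise orthogonal, since
their Fourier series are supported on different lines. If $\delta$ contains
no pair, then $L_\delta\neq0$, as its lowest Fourier coefficient shows.
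Two elementary bounds will be used:
\begin{enumerate}
\item[(N1)] A function on a torus that is congruent modulo $\Z$ to a
non-constant affine function has squared norm at least $1/12$. Equality
holds only if its values lie in $[-\frac12,\frac12]$.
\item[(N2)] A function of mean zero with values in $\theta+\Z$, where
$0\leq\theta\leq1$, has squared norm at least $\theta(1-\theta)$.
\end{enumerate}

For linearly independent $a,b$, we call $(a,b,-a-b)$ a {\it triangle} and
$(2a,-a,2b,-b,-a-b)$ a {\it kite}. The next lemma recovers the known cases
$m\leq2$ of Conjecture \ref{conj}.

\begin{lemma}\label{ranktwo}
\begin{enumerate}
\item[(a)] Let $m=2$. If $B$ has no zero vector and no pair, has a
non-neutral class, and satisfies $|L|\leq\frac12$, then $B$ is a triangle or
a kite.
\item[(b)] An admissible $B$ consists of pairs if $m=1$, and of a triangle
and pairs if $m=2$.
\end{enumerate}
\end{lemma}

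\begin{proof}
In (a) there are at least three non-neutral classes, because $\sigma(B)=0$.
Since $\|L\|^2\leq\frac14$, there are exactly three classes, and equality
holds in (N1) for each of them. With $\sigma=\sigma(\delta)$, this means
that $L_\delta=\psi(\sigma)$ or
$L_\delta=\psi(\sigma+\frac12)=\psi(2\sigma)+\psi(-\sigma)$. Hence
$\delta=(\sigma)$ or $\delta=(2\sigma,-\sigma)$. As $L\neq0$, the number $s$
is odd. This proves (a).

If $m=1$ in (b), then $L=0$, so $B$ consists of pairs. If $m=2$, remove all
pairs and apply (a). A kite is the Gale dual of $\{0,e_1,2e_1,e_2,2e_2\}$,
whose Hessian $ab$ is not a square.
\end{proof}

\section{The General Case}

In this section we prove Theorem \ref{thm:general}. Part (a) follows from
Proposition \ref{criterion} and the next statement.

\begin{prop}\label{width}
An admissible configuration with $n\geq2$ has a Cayley decomposition of
length two.
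\end{prop}

\begin{proof}
We use induction on $n$. Deleting repetitions does not change the set of
forms $Q_\ell$, so we may assume that the points are distinct. For $m=1$ use
Lemma \ref{ranktwo}(b). Let $m\geq2$.

Suppose that all circuits have dimension $n$. Then any $n+3$ points form an
admissible configuration of codimension two whose Gale vectors are pairwise
non-parallel. This contradicts Lemma \ref{ranktwo}(b). So there is a circuit
$Z$ with $0<\dim Z<n$. Either $H_{A/Z}=0$ or $A/Z$ is admissible. By Lemma
\ref{basic}(b) or by induction, some affine function maps $A/Z$ onto
$\{0,1\}$. We pull it back to $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(b)]
Smoothness means that, at each vertex $v$ of $P$, the set $A-v$ generates a
semigroup isomorphic to $\N^n$. The faces of $A$ inherit this property.
We begin with two remarks on smooth configurations; compare Di Rocco
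\cite{dr}.

First, the indicator function of a block in a Cayley decomposition of length
at least two is a non-negative integer combination of primitive facet
functionals. So the decomposition can be refined to a {\it facet
decomposition} $A_0,\dots,A_c$, whose indicators are themselves primitive
facet functionals. Since $P$ is simple, the polytopes
$P_i=\operatorname{conv}(A_i)$ are parallel faces of dimension $n-c$. Each
vertex of $P_i$ is joined by an edge to a vertex of $P_j$ that lies on the
same $n-c$ remaining facets. Hence the $P_i$ have the same normal fan. By
\eqref{mu},
\begin{equation}\label{block}
Q_\ell=\begin{pmatrix}0&M\\M^T&N\end{pmatrix},
\end{equation}
where $M$ runs over all $c\times(n-c)$-matrices as $\ell$ runs over $V$.

Second, suppose that $H=0$. By Lemma \ref{basic}(b), there is a facet
decomposition for which the rows of a generic $M$ are dependent. Then
$c>n-c$, and the generic corank of $Q_\ell$ is $2c-n$.

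Now let $A$ be smooth and admissible. By Proposition \ref{width} it has a
facet decomposition with $c\geq1$. By Lemma \ref{basic}(c), it suffices to
find a Cayley decomposition of length at least $r+1$. We may thus assume
that $k=n-2c>0$.

Let $\ell\in V(A_i)$, and let $N$ be its Hessian matrix for $A_i$. The
polynomial $H(\ell'+\tau\ell)$ has degree at most $k$ in $\tau$. The
coefficient of $\tau^k$ is the determinant of \eqref{block}, with this $N$
and with $M=M(\ell')$. So that determinant is a square as a polynomial in
$M$. Suppose that $\operatorname{rank}N>k$. Diagonalize $N$ so that its
first $k+1$ diagonal entries are $1$, and let $M$ have the rows
$\alpha e_k+\beta e_{k+1},e_{k+2},\dots,e_{k+c}$. The determinant becomes
$\pm(\alpha^2+\beta^2)$, which is not a square. Hence $N$ always has corank
at least $c$.

By the second remark, each $A_i$ has a facet decomposition of some length
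$c_i+1$ with $2c_i-(n-c)\geq c$, that is, $c_i\geq r$. The one for $A_0$ is
given by facet functionals $\nu_0,\dots,\nu_{c_0}$ of $P$. Their sum is $1$
on $A_0$, and so it is a constant $\kappa_i$ on $A_i$. Consider the $n-c$
edges at a vertex of $P_i$. Since the normal fans agree, $c_0$ of them have
lattice length $\kappa_i$. Also $c_i$ of them have length $1$. As
$c_0+c_i>n-c$, we get $\kappa_i=1$. So $\nu_0,\dots,\nu_{c_0}$ define a
Cayley decomposition of $A$ of length at least $r+1$.
\end{proof}

\section{Codimension three}

\begin{theorem}\label{rankthree}
Let $B$ be admissible with $m=3$ and without pairs. Then $B$ has four
elements, or is a union of two triangles, or is the list \eqref{galeten}.
\end{theorem}

Under these hypotheses $s$ is even and $L$ takes values in $\{-1,0,1\}$.
A {\it flat} is the sublist of all vectors of $B$ in a plane spanned by two
of them. A flat $\Pi$ containing a class $\delta$ is {\it transverse} to
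$\delta$ if $\sigma(\Pi)$ is not on the line spanned by $\delta$.

\begin{lemma}\label{flats}
Let $B$ be as in Theorem \ref{rankthree}. There are at most $11$ classes,
none of them is neutral, and each has either $0$ or $3$ transverse flats.
Every flat consists of
\begin{center}
{\rm(i)} two vectors,\quad {\rm(ii)} a triangle,\quad
{\rm(iii)} a triangle and one extra vector,\\ or {\rm(iv)} a kite.
\end{center}
\end{lemma}

\begin{proof}
Consider first a flat $\Pi$ with at least two non-neutral classes. Its
complement corresponds to a circuit $Z$, with relation $v$. If
$\sigma(\Pi)\neq0$, then the Gale dual $\Pi\cup\{-\sigma(\Pi)\}$ of $A/Z$
has a non-neutral class. By Lemmas \ref{minors}(c) and \ref{ranktwo}(b), it
consists of a triangle and pairs. So $\Pi$ is of type (i) or (iii).

If $\sigma(\Pi)=0$, then $L_\Pi$ takes values in $\frac12\Z$. It is the
average of $L$ over the circles parallel to $v$. On a generic circle the
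jumps coming from different classes occur at different points, so $L$ is not
constant there. Hence $|L_\Pi|<1$, and $\Pi$ is of type (ii) or (iv) by
Lemma \ref{ranktwo}(a). None of the four types contains a neutral class.

Now let $\delta$ be any class, and choose an affine plane across which
$L_\delta$ jumps. On that plane $L-L_\delta$ has mean zero and takes at most
two values, which differ by $1$. Its squared norm there is thus at most
$\frac14$. It is the orthogonal sum of the functions
$L_{\Pi\setminus\delta}$ over the flats $\Pi\supset\delta$. By (N1), at most
three of these flats are transverse. Their sums are pairwise non-parallel
modulo $\delta$ and add up to zero modulo $\delta$. So their number is $0$
or $3$.

There are at least four non-neutral classes, since their sums span $V^*$ and
add up to zero. If $\delta$ were neutral, they would lie in different flats
through $\delta$, all transverse to $\delta$. So no class is neutral, and
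our list of flats is complete.

Every type of flat contains a class with only one vector. So $L$ has a jump
of size one, and it vanishes on an open set. Thus $\|L\|^2<1$, and (N1)
allows at most $11$ classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rankthree}]
Suppose first that some flat is a kite, and let $\delta=(2a,-a)$ be one of
its classes. Let $\kappa\geq1$ be the number of kites through $\delta$. Each
has three further vectors, with sum $-a$. The other flats through $\delta$
are of type (iii). Each has two further vectors, with sum $-2a$ or $a$. Let
these sums occur $\alpha$ and $\beta$ times.

The relation $\sigma(B)=0$ gives $\beta=2\alpha+\kappa-1$. Since
$s=2+3\kappa+2\alpha+2\beta$, the number $\kappa$ is even. The number of
classes is
$$1+2(\kappa+\alpha+\beta)=4\kappa+6\alpha-1\leq11 .$$
Hence $\kappa=2$, $\alpha=0$ and $s=10$. The two kites supply
$2b,-b,-a-b$ and $2c,-c,-a-c$, with $a,b,c$ independent. The flat spanned by
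$b$ and $c$ must be a kite, which supplies $-b-c$. The tenth vector is then
$a+b+c$, and $B$ is the list \eqref{galeten}.

From now on no flat is a kite. Then all classes have one element, except
possibly for one class with two. For a vector $u$ that is alone in its
class, let $t(u)$ be the number of flats in which $u$ belongs to a triangle.
Let $t'(u)$ be the number of flats of type (iii) with extra vector $u$. The
flats transverse to $u$ are those of type (i), and those of type (iii) with
$u$ in the triangle. If there are three of them, then
\begin{equation}\label{count}
s-4=2t(u)+3t'(u).
\end{equation}
If there are none, then $\sigma(B)=0$ gives $t(u)=1$ and $s=3+3t'(u)$. In
either case, $s=6$ implies that $B$ contains a triangle, whose complement is
again a triangle. It remains to exclude $s\geq8$.

\smallskip
{\it Case 1: there is a class $(b,b')$.} Then $s\leq12$. Any other vector
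$u$ spans with $b$ a flat of type (iii) that is transverse to $u$. So
\eqref{count} holds and $t(u)\geq1$. For $s=8$ we get $t(u)=2$, and for
$s=10$ we get $t(u)=3$. In both cases all the vectors $u$ lie in the same
positive number of triangles that avoid $b$ and $b'$. Adding up these
triangles shows that the $u$ have sum zero. Then $b+b'=0$, a contradiction.

For $s=12$ there are five flats through $(b,b')$. The two further vectors
have sum $-b$ in $\alpha$ of them and $-b'$ in $\beta$ of them, where we may
take $\alpha<\beta$. From $(\alpha-1)b+(\beta-1)b'=0$ we get either
$(\alpha,\beta)=(0,5)$, or $(\alpha,\beta)=(2,3)$ and $b=-2b'$. Restrict $L$
to a generic plane $b'=\theta$, and apply (N2) to the five orthogonal
summands given by these flats. In the first case the resulting lower bound
for the squared norm tends to $\frac54$ as $\theta\to\frac12$. In the second
it tends to $\frac24+\frac9{16}=\frac{17}{16}$ as $\theta\to\frac14$. Both
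contradict $|L|\leq1$.

\smallskip
{\it Case 2: all classes have one element.} Then $s$ is $8$ or $10$. It is
not divisible by $3$, so \eqref{count} holds for all $u$. If $s=8$, then
$t(u)=2$ for all $u$, and there would be $16/3$ triangles.

Let $s=10$. Then $(t(u),t'(u))$ is $(3,0)$ or $(0,2)$. In particular there is
a triangle, so at least seven vectors have $t=3$. Adding up all triangles
shows that these vectors have sum zero. The remaining ones, at most three,
also have sum zero, but they contain no pair and no triangle. So there are
none. Thus no flat is of type (iii), and the flats of type (i) are the edges
of a cubic graph on $B$.

The relation $\sigma(B)=0$ says that the neighbors of each $u$ add up to
$2u$. Hence the adjacency matrix has the eigenvalues $3,2,2,2$. Its trace is
$0$ and the trace of its square is $30$. So the other six eigenvalues have
sum $-9$, and their squares have sum $9$. This violates the Cauchy--Schwarz
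inequality.
\end{proof}

Each pair raises $r$ by one and contributes one block. Together with Lemma
\ref{ranktwo}(b), this gives the following consequence.

\begin{prop}\label{lowcodim}
An admissible configuration with $m\leq3$ has a Cayley decomposition of
length $r+1$, unless its Gale dual consists of \eqref{galeten} and pairs.
In the latter case $n\geq6$.
\end{prop}

\section{Fourfolds}

\begin{theorem}\label{fourfolds}
Every gkz-rational configuration of dimension four is an essential Cayley
configuration.
\end{theorem}

\begin{proof}
The configuration $A$ is admissible, and $H=q^2$ for a quadratic form $q$.
Suppose that $A$ has no Cayley decomposition of length three. By Proposition
\ref{lowcodim} we have $m\geq4$, so $s\geq9$. We derive a contradiction in
each of three cases, which together cover all possibilities.

\smallskip
{\it Case 1: some $Q_\ell$ has rank three.}
These $\ell$ form a non-empty open subset of the hypersurface $H=0$. By Lemma
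\ref{line}, each kernel is spanned by a function with values $0$ and $1$.
There are finitely many such functions. So there is a Cayley decomposition
$A_0\cup A_1$ for which $\mu_0$ vanishes on a hypersurface of $V$. The map
$\mu_0$ is non-zero and has image $K=E_0\cap E_1$. Therefore $K$ is a line,
and \eqref{split} holds with $\dim\bar A_0+\dim\bar A_1=2$.

Suppose that $\bar A_0$, say, has dimension zero. Keeping only two points of
$A_0$ gives an admissible configuration, by \eqref{split} and Lemma
\ref{minors}(a). Removing the corresponding pair shows that $\bar A_1$ is
admissible. By Proposition \ref{width}, $\bar A_1$ splits into two blocks.
Together with $A_0$ they form a Cayley decomposition of length three.

Suppose that both $\bar A_i$ have dimension one. The product of the linear
forms $H_{\bar A_0}$ and $H_{\bar A_1}$ is a non-zero square on the
hyperplane $\mu_0+\mu_1=0$, so they are proportional there. Hence
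$H_{\bar A_i}$ is a non-zero multiple of $\mu_i$. The form $H_{\bar A_i}$
vanishes on the relation between two equal points of $\bar A_i$, whereas
$\mu_i$ would not, since the points of $A$ are distinct. So the points of
$\bar A_i$ are distinct. Moreover $\mu_i$ is non-zero on the relation among
any three of them, because $H_{\bar A_i}$ is.

Each block has at least three points, and one has at least four. Take four
points from that block and three from the other. By \eqref{split} they form
an admissible configuration of codimension two. Its Gale dual consists of
four pairwise non-parallel vectors, and of three parallel vectors with sum
zero. It has four non-neutral classes, contrary to Lemma \ref{ranktwo}(b).

\smallskip
{\it Case 2: no $Q_\ell$ has rank three, and $q$ has rank at least two.}
Choose $q$-orthogonal vectors $\ell_0,\ell_1\in V$ with $q(\ell_0)=1$ and
$q(\ell_1)=-1$. The operators $J_\ell=Q_{\ell_0}^{-1}Q_\ell$ are self-adjoint
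for $Q_{\ell_0}$. For $\ell\perp\ell_0$ we have
$\det(\tau+J_\ell)=(\tau^2+q(\ell))^2$, and every eigenspace of $J_\ell$ has
dimension at least two. Hence $J_\ell^2=-q(\ell)$, first for $q(\ell)\neq0$
and then for all $\ell\perp\ell_0$ by continuity.

The eigenspaces $W^+$ and $W^-$ of $J_{\ell_1}$ are orthogonal
non-degenerate planes. Choose bases $e_1^\pm,e_2^\pm$ of isotropic vectors
in them. If $\ell\perp\ell_0,\ell_1$, then $J_\ell$ anticommutes with
$J_{\ell_1}$, so it maps $W^\pm$ into $W^\mp$. It also preserves isotropy,
since its square is a scalar. So the matrix $(Q_\ell(e_i^+,e_j^-))$ has at
most one non-zero entry in each row and each column. That is, it is diagonal
or antidiagonal. These matrices form a linear space, so after renumbering
they are all antidiagonal.

It follows that the complementary planes $U_i=\langle e_i^+,e_i^-\rangle$
are totally isotropic for every $Q_\ell$. Lift them to $R$. Then
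$$R=\C\one\oplus U_1\oplus U_2,\qquad U_1U_1\subset R,\qquad U_2U_2\subset R .$$
Let $R^k$ be the span of the products of $k$ elements of $R$. A cubic
monomial has two factors from the same $U_i$, so $R^3=R^2$. Since $R$
separates the points of $A$, we get $R^2=\C^s$. Thus multiplication
$U_1\otimes U_2\to\C^s/R$ is onto. It is bijective because $m\geq4$.

For $x,y\in U_1$, let $\pi(x,y)$ be the $U_2$-component of $xy$. Computing
$xyx'$ modulo $R$ in two ways gives $x'\otimes\pi(x,y)=x\otimes\pi(x',y)$
for all $x'\in U_1$. Taking $x'$ independent of $x$, we find $\pi=0$. So
$\C\one\oplus U_1$ is a three-dimensional subalgebra of $\C^s$ contained in
$R$. Its minimal idempotents define a Cayley decomposition of length three.

\smallskip
{\it Case 3: $H$ is the fourth power of a linear form.}
Circuit relations span $V$, so one of them satisfies $H(v)\neq0$. Its support
$Z$ is an admissible circuit of dimension four. The six non-zero coordinates
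of $v$ therefore form three pairs.

Let $p\in A\setminus Z$. The Gale dual of $Z\cup\{p\}$ consists of a triangle
and two pairs $\pm x,\pm y$. Its Hessian $x^2y^2$ is a fourth power, so $x$
and $y$ are parallel. The Gale vector of $p$ is the only one that vanishes
on $v$. Hence it belongs to the triangle, together with the vectors of two
points $z,z'\in Z$ such that $v_z=-v_{z'}$. A non-zero relation with $x=0$ is
supported on $\{p,z,z'\}$, so these three points are collinear. Put
$Z_p=\{z,z'\}$.

Suppose that $Z_p$ and $Z_{p'}$ share exactly one point. By Proposition
\ref{lowcodim}, $Z\cup\{p,p'\}$ has a Cayley decomposition of length three.
Each block meets $Z$ in a non-empty set on which $v$ has sum zero, hence in
exactly two points. But three collinear points always lie in one block, so
the three points of $Z_p\cup Z_{p'}$ lie in one block. This is impossible.

Thus any two of the sets $Z_p$ are equal or disjoint. Complete them to a
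partition of $Z$ into three sets $\{z,z'\}$ with $v_z=-v_{z'}$. The three
indicator functions are affine on $Z$. Their affine extensions are constant
on each line spanned by a set $Z_p$. They therefore define a Cayley
decomposition of $A$ of length three.
\end{proof}

\section{Two sixfolds}

Let $A_{11}$ be obtained from $A_{10}$ by adding the monomial
$t_1t_2t_3u_1u_2u_3$ to \eqref{ten}. It has dimension six and codimension
four. In coordinates $\lambda_1,\dots,\lambda_4$ on $V$, its Gale dual is
$$2\lambda_i\quad(1\leq i\leq4),\qquad
-\lambda_i-\lambda_j\quad(1\leq i<j\leq4),\qquad
\Lambda=\lambda_1+\lambda_2+\lambda_3+\lambda_4 .$$
The new point has the Gale vector $2\lambda_4$. Setting $\lambda_4=0$ gives
\eqref{galeten}.

\begin{prop}\label{examples}
The configurations $A_{10}$ and $A_{11}$ are admissible. Neither has a
Cayley decomposition of length four.
\end{prop}

\begin{proof}
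For $A_{11}$, the form $G_\ell$ of Lemma \ref{basic}(d) is the Jacobian
matrix of the four functions
$$\log\frac{\lambda_i^2\,\Lambda}{\prod_{j\neq i}(\lambda_i+\lambda_j)} .$$
Let $\varepsilon$ be the third elementary symmetric polynomial in the
$\lambda_i$. It is irreducible, and
$\prod_{j\neq i}(\lambda_i+\lambda_j)=\lambda_i^2\Lambda+\varepsilon$. So
the four functions are constant on $\varepsilon=0$. At a generic point of
this cubic, $G_\ell$ has corank at least three, and $Q_\ell$ has corank at
least two. Hence $\varepsilon^2$ divides the sextic $H$. At $(1,1,1,1)$ the
matrix of $G_\ell$ is $(\delta_{ij}-\frac14)$, which has rank three.
Therefore $H=\varepsilon^2$.

Since $L$ is odd, it remains to show that $L+\frac{11}2\geq4$. For generic
$\lambda_i\in(-\frac12,\frac12)$ we have
$$L+\tfrac{11}2=\#\{i:\lambda_i<0\}+\#\{i<j:\lambda_i+\lambda_j>0\}
-\lfloor\Lambda\rfloor .$$
If $\Lambda>1$, then all six sums $\lambda_i+\lambda_j$ are positive, and the
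total is at least $5$. If $0<\Lambda<1$, then at least three sums are
positive, and all six are unless some $\lambda_i$ is negative. If
$\Lambda<0$ and $k$ of the $\lambda_i$ are negative, then the total is at
least $k+\binom{4-k}2+1\geq4$.

So $A_{11}$ is admissible. Its subconfiguration $A_{10}$ has Hessian
$(\lambda_1\lambda_2\lambda_3)^2$ and is admissible by Lemma
\ref{minors}(a). Neither Gale dual contains a pair, so four blocks would
require twelve points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
The only-if direction follows from Propositions \ref{criterion} and
\ref{lowcodim} and Lemma \ref{basic}(c). Essential Cayley configurations are
gkz-rational by \cite[Theorem 1.5]{cds}.

Let $B$ consist of \eqref{galeten} and $k$ pairs, so that $r=3+k$. Every
non-zero relation has at least five non-zero coordinates, so the points are
distinct. The configuration is admissible by Proposition \ref{examples} and
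Lemma \ref{minors}(b), and hence it is gkz-rational. In a Cayley
decomposition we can merge the blocks that meet a given pair and then delete
that pair. This lowers the length by at most one. A decomposition of length
$r+1$ would thus give one of length at least four for $A_{10}$, which is
impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
For odd $n$ there are no gkz-rational configurations, by Proposition
\ref{criterion}, and there are no essential Cayley configurations. The case
$n=2$ is in \cite{cds}, and the case $n=4$ is Theorem \ref{fourfolds}. For
$n=6+2k$, the list \eqref{galeten} with $k$ pairs added gives a
counterexample.
\end{proof}

We have not obtained an explicit list of the gkz-rational configurations
with $n\geq6$ and $m\geq4$. The first open question is whether $A_{10}$ and
$A_{11}$ are the only counterexamples of dimension six. A second question
concerns Theorem \ref{thm:general}(a). Conjecture \ref{conj} predicted a
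Cayley decomposition of length $r+1$ in dimension $2r$. Does every
gkz-rational configuration have one whose length grows linearly with $r$?

\begin{thebibliography}{99}

\bibitem{agv}
V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko,
{\it Singularities of Differentiable Maps, Volume II}, Birkh\"auser, 1988.

\bibitem{bb}
J.~P. Bell and J.~W. Bober, Bounded step functions and factorial ratio
sequences, {\it Int. J. Number Theory} {\bf 5} (2009), 1419--1431.

\bibitem{bh}
L.~Borisov and R.~P. Horja, On the better behaved version of the GKZ
hypergeometric system, {\it Math. Ann.} {\bf 357} (2013), 585--603.

\bibitem{brs}
H.-C. Graf von Bothmer, K.~Ranestad and F.~Sottile, Linear precision for
toric surface patches, {\it Found. Comput. Math.} {\bf 10} (2010), 37--66.

\bibitem{cd}
E.~Cattani and A.~Dickenstein, Planar configurations of lattice vectors and
GKZ-rational toric fourfolds in $\CP^6$, {\it J. Algebraic Combin.} {\bf 19}
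(2004), 47--65.

\bibitem{cdrv}
E.~Cattani, A.~Dickenstein and F.~Rodriguez Villegas, The structure of
bivariate rational hypergeometric functions, {\it Int. Math. Res. Not.}
(2011); arXiv:0907.0790.

\bibitem{cds}
E.~Cattani, A.~Dickenstein and B.~Sturmfels, Rational hypergeometric
functions, {\it Compositio Math.} {\bf 128} (2001); arXiv:math/9911030.

\bibitem{cc}
R.~Curran and E.~Cattani, Restriction of $A$-discriminants and dual defect
toric varieties, {\it J. Symbolic Comput.} {\bf 42} (2007), 115--135.

\bibitem{dk}
V.~I. Danilov and A.~G. Khovanskii, Newton polyhedra and an algorithm for
computing Hodge--Deligne numbers, {\it Math. USSR Izvestiya} {\bf 29}
(1987), 279--298.

\bibitem{dr}
S.~Di Rocco, Projective duality of toric manifolds and defect polytopes,
{\it Proc. London Math. Soc.} {\bf 93} (2006), 85--104.

\bibitem{fi}
K.~Furukawa and A.~Ito, A combinatorial description of dual defects of toric
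varieties, {\it Commun. Contemp. Math.} {\bf 23} (2021).

\bibitem{gkzbook}
I.~M. Gel'fand, M.~M. Kapranov and A.~V. Zelevinsky, {\it Discriminants,
Resultants and Multidimensional Determinants}, Birkh\"auser, 1994.

\bibitem{gkz89}
I.~M. Gel'fand, A.~V. Zelevinsky and M.~M. Kapranov, Hypergeometric
functions and toral manifolds, {\it Funct. Anal. Appl.} {\bf 23} (1989),
94--106.

\bibitem{hk}
J.~Hofscheier and V.~Kurylenko, A proof of the Cayley lattice polytope
conjecture, arXiv:2612.28834.

\bibitem{kn}
V.~Kurylenko and B.~Nill, Preserving Hodge vectors of lattice polytopes,
arXiv:2602.20765.

\bibitem{sound}
K.~Soundararajan, Integral factorial ratios, arXiv:1901.05133.

\end{thebibliography}
\end{document}
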